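\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\T{\mathbb T}
\def\e{\varepsilon}
\def\dg{^\circ}
\def\de{\,\mathrm d}

\title{The packing density of the Reuleaux triangle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the largest density of a packing of the plane by congruent Reuleaux triangles. It equals $0.92956\ldots$ and is attained by a periodic packing with three triangles per cell. This disproves the conjectured value $0.92288\ldots$, given by a double lattice. The upper bound combines a rough estimate along the Voronoi diagram, a sharp analysis of two kinds of gaps, and a redistribution of area around each triangle. As a consequence, we show that the Reuleaux triangle is not the body of constant width that packs best.
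\end{abstract}

\maketitle

\section{Introduction}
The \emph{packing density} $\delta(K)$ of a plane convex body $K$ is the largest fraction of the plane that can be covered by non-overlapping congruent copies of $K$. We refer to the books \cite{FT,BMP} for the history of the subject. By a theorem of L. Fejes T\'oth, $\delta(K)$ is at most the ratio between the area $|K|$ and the area of the smallest hexagon containing $K$. This bound is sharp when the hexagon tiles the plane, in particular when $K$ is centrally symmetric. For other bodies, exact values are rare. The usual candidates are the \emph{double lattice} packings of G. and W. Kuperberg \cite{KK}, made of translates of $K$ and $-K$. Hales and Kusner \cite{HK} proved, with computer assistance, that a double lattice is optimal for the regular pentagon.

Bodies of constant width show well the effect of rotations. If only translates are allowed, they pack in the same patterns as the disk. By the Blaschke-Lebesgue Theorem, the worst one is then the Reuleaux triangle $\T$, the intersection of three unit disks centered at the vertices of an equilateral triangle of side $1$. With rotations, $\T$ packs better than the disk. Its packings were studied by G. and R. Blind \cite{BB1,BB2} and by Resnikoff \cite{Re}; see also \cite{AJT} for a numerical study of curved triangles. To our knowledge, the best bounds so far were
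\begin{equation}\label{old}
0.92288\ldots=\frac{2(\pi-\sqrt3)}{\sqrt{15}+\sqrt7-2\sqrt3}\le\delta(\T)\le0.947\ldots
\end{equation}
The lower one comes from a double lattice. Resnikoff \cite{Re} conjectured that it is the largest packing density of any body of constant width. This contains two assertions: the lower bound in \eqref{old} is sharp, and $\T$ maximizes $\delta$ among bodies of constant width.

Our main result gives the exact value of $\delta(\T)$.

\begin{theorem}\label{main}
The packing density of the Reuleaux triangle is
\[
\delta(\T)=\frac{\pi-\sqrt3}{\sqrt3\,L^2}=0.92956\ldots,\qquad\text{where}\quad
L=\frac{1+\sqrt{21}}4-\frac14\sqrt{\frac{14\sqrt{21}-54}3}.
\]
\end{theorem}

Thus the first assertion is false. Knowing $\delta(\T)$, we can also refute the second.

\begin{theorem}\label{second}
There is a body $K$ of constant width with $\delta(K)>0.9345>\delta(\T)$.
\end{theorem}

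Let us outline the proof of Theorem \ref{main}. In the optimal packing, half of the gaps between the triangles contain one corner and the other half contain two. For an arbitrary packing, we cut the uncovered region along the Voronoi diagram and compare each part with these two models. A rough estimate shows that every part has area to spare, unless it resembles one of the models. For the remaining gaps, the area is that of a quadrilateral or a pentagon up to a constant, and we estimate it sharply. A gap with two corners can be slightly smaller than its model, so no gap-by-gap argument can succeed. We show that the loss is always recovered by going once around a suitable triangle. Moving area between neighboring cells is a classical device in packing problems, see e.g. \cite{He,HK}. Our proof needs no computer: every numerical value below is an evaluation of an explicit elementary function.

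Throughout the paper, a \emph{body} of a packing is a copy of $\T$; recall that $|\T|=(\pi-\sqrt3)/2$. We identify the length of an arc of radius $1$ with its angle, often written in degrees. We denote by $[P_1,\dots,P_k]$ the signed area of a closed polygon, and we set $t_+=\max(t,0)$ and $\e=10^{-3}$.

\section{The optimal packing and a first reduction}

\subsection{The optimal packing}\label{sspack}
Define acute angles by
\[
\cos\beta=\frac{7-\sqrt{21}}4,\qquad \cos\psi_0=\frac34,\qquad y_0=60\dg-\psi_0,\qquad x_0=60\dg-2y_0 .
\]
Then $\psi_0\simeq41.410\dg$, $y_0\simeq18.590\dg$, $x_0\simeq22.819\dg$, and
\[
L=2-\cos\beta-\frac{\sin\beta}{\sqrt3}=2-\frac2{\sqrt3}\cos\Big(\beta-\frac\pi6\Big)\simeq0.935661 .
\]
Give the lattice point $L(m+ne^{i\pi/3})$ the color $m+2n$ modulo $3$. At each point of color $k$ we center a body having a vertex at the relative position $v_k$, where
\[
v_0=-\frac{e^{i(\beta-\pi/6)}}{\sqrt3},\qquad v_1=-\overline{v_0},\qquad v_2=\frac{e^{i\pi/6}}{\sqrt3}.
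\]

\begin{proposition}\label{lower}
These bodies form a packing, of density $(\pi-\sqrt3)/(\sqrt3L^2)$.
\end{proposition}
\begin{proof}
Since $\sqrt3L>2/\sqrt3$, only bodies at adjacent lattice points can meet. The arrangement is invariant under the rotations by $2\pi/3$ about lattice points, and under the reflection in the line $\operatorname{Re}z=L/2$, which exchanges the colors $0$ and $1$. So it is enough to consider the pairs $\{0,L\}$ and $\{0,Le^{i\pi/3}\}$. We have
\[
(L+v_1)-v_0=2,\qquad (Le^{i\pi/3}+v_2)-v_0=\frac{3+i\sqrt7}2 .
\]
Both numbers have modulus $2$. As a body lies in the unit disk centered at any of its vertices, there is no overlap. The area per body is $\sqrt3L^2/2$.
\end{proof}

We need some constants attached to this packing. Let
\[
F(w)=\frac w4\sqrt{16-w^2}-\frac{w+2}4\sqrt{w(4-w)},\qquad w_0=4\sin\frac{x_0}2=2-2\cos\beta,
\]
so that $F(w_0)=(3\sqrt7-\sqrt3)/8-(2-\cos\beta)\sin\beta\simeq-0.336279$. We set
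\begin{gather*}
\gamma_1=\frac{\sqrt7+\sqrt3}4-\frac\pi3\simeq47.253\,\e,\qquad
\gamma_2=F(w_0)+\frac{\sqrt3}2-\frac\pi6\simeq6.148\,\e,\\
\lambda=\frac3\pi(\gamma_1-\gamma_2)\simeq0.039253,\qquad M=\gamma_1-2\gamma_2\simeq34.958\,\e .
\end{gather*}
The numbers $\gamma_1,\gamma_2$ are the areas of the two kinds of gaps. Expanding $L^2$, one checks that
\begin{equation}\label{ident}
|\T|+\pi\lambda-2M=|\T|+\gamma_1+\gamma_2=\frac{\sqrt3}2L^2 .
\end{equation}

\subsection{The Voronoi diagram}
It is classical that $\delta(\T)$ is the supremum of the densities of periodic packings. Fix such a packing. With an arbitrarily small loss of density, we may assume that the bodies are pairwise disjoint. We pass to a sublattice with long periods, and call $N$ the number of bodies per period. After small independent translations of these $N$ bodies, we may also assume that:
\begin{itemize}
\item no point has four nearest bodies;
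\item if a point has three nearest bodies, no two of its nearest points lie in opposite directions;
\item the shortest segment between two Voronoi neighbors is not an extreme normal at a vertex of either body.
\end{itemize}
Indeed, each condition fails only on a set of translations of positive codimension.

We parametrize the boundary of a body by the angle $\theta$ of its outer normal. The radius of curvature $\rho$ equals $1$ on three intervals of length $60\dg$, the \emph{arcs}, and $0$ on the three remaining ones, the \emph{corners}. Let $r$ be the distance to the union of the bodies. The Voronoi cell of a body is obtained by attaching normal segments to it, so it is a topological disk. By Euler's formula, the diagram has $2N$ vertices per period.

Consider a point moving on an edge between two bodies. Let $n_1,n_2$ be the outer normals at its nearest points, and let $\pi-2\varphi$ be the angle between them, with $0\le\varphi<\pi/2$. The edge is orthogonal to $n_1-n_2$, and $r$ varies along it at the rate $\sin\varphi$. This rate vanishes only at the midpoint of the shortest segment between the two bodies, where $r$ is minimal. When this midpoint lies on the edge, we call the segment a \emph{cut} and we split the edge there.

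The diagram is thus divided into curves on which $r$ increases. We call them \emph{horns}. Let $\theta_1,\theta_2\ge0$ be the angles by which $n_1,n_2$ have turned since the start of a horn, where $r=r_0$ and $\varphi=\varphi_0$. Then
\begin{equation}\label{ode}
(\rho_1+r)\de\theta_1=(\rho_2+r)\de\theta_2=\cot\varphi\de r,\qquad \varphi=\varphi_0+\frac{\theta_1+\theta_2}2 .
\end{equation}

At a Voronoi vertex with normals $n_1,n_2,n_3$, the function $r$ increases away from the vertex along the edge between the first two bodies if and only if $n_3$ lies in the smaller angle between $n_1$ and $n_2$. So there are two kinds of vertices. At a \emph{peak}, three horns end, and their final values of $2\varphi$ add up to $\pi$. At a \emph{junction}, two horns end and one starts. Each horn starts either at a cut or at a junction. The two horns starting at the same cut are called \emph{opposite}.

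The normal segments to a horn $\mathcal H$ sweep an area $|\mathcal H|=\sum_i\int(\rho_ir+r^2/2)\de\theta_i$. Their feet cover the lengths $s_i=\int\rho_i\de\theta_i$ on the two bodies. We put
\[
J(\mathcal H)=|\mathcal H|-\lambda(s_1+s_2).
\]
The swept regions fill the uncovered part of the plane, and each body has perimeter $\pi$. In view of \eqref{ident}, the upper bound in Theorem \ref{main} amounts to
\begin{equation}\label{goal}
2NM+\sum_{\mathcal H}J(\mathcal H)\ge0,
\end{equation}
the sum being taken over one period.

\subsection{A first estimate}
Suppose that a horn starts at a cut. If the cut meets the $i$-th body at a corner, its direction divides this corner into two angles, and we call $\alpha_i$ the one on the side of the horn. Otherwise we put $\alpha_i=0$. The \emph{opening} of the horn is $\alpha=\alpha_1+\alpha_2$. The openings of two opposite horns either both vanish, or are positive with sum $60\dg$ or $120\dg$. A horn starting at a junction is given the opening $0$.

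For $0<m<1/6$ and $0\le\alpha\le120\dg$, define $g(s)=(\tan s-s)/2$ and
\begin{equation}\label{defH}
H_m(\alpha)=\min_{0\le s<(\pi-\alpha)/2}\ \int_0^s\Big(\frac{\cos^2(\alpha/2)}{\cos^2(t+\alpha/2)}-1-2m\Big)\de t .
\end{equation}
A direct computation gives
\begin{equation}\label{formH}
H_m(\alpha)=\sqrt{1+2m}\,\sin s-(1+2m)s,\qquad s=\arccos\frac{\cos(\alpha/2)}{\sqrt{1+2m}}-\frac\alpha2,
\end{equation}
and $H_m'(\alpha)=\frac12\big(\sqrt{2m+\sin^2(\alpha/2)}-\sin(\alpha/2)\big)^2$. Hence $H_m$ is increasing and concave. The values that we use are listed in the Appendix.

\begin{lemma}\label{horn}
Let $\mathcal H$ be a horn of opening $\alpha$, along which $r$ increases from $r_0$ to $r_1$. Then $\sec s_i\le1+r_1$ for $i=1,2$, and
\begin{align}
|\mathcal H|&\ge g(s_1)+g(s_2),\label{h1}\\
|\mathcal H|-m(s_1+s_2)&\ge-\tfrac{4\sqrt2}3(m-r_0)_+^{3/2},\label{h2}\\
|\mathcal H|-m(s_1+s_2)&\ge H_m(\alpha).\label{h3}
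\end{align}
\end{lemma}
\begin{proof}
We treat the first body, the second one being symmetric. Let $s$ be the length covered on it so far. The area swept on this side is at least $\frac12\int((1+r)^2-1)\de s$. Where $\rho_1=1$, \eqref{ode} gives $\de\theta_2\ge\de\theta_1$ and
\begin{equation}\label{growth}
\frac{\de}{\de s}\log(1+r)=\tan\varphi .
\end{equation}
Therefore $\theta_2\ge s$, $\varphi\ge s$ and $1+r\ge(1+r_0)\sec s\ge1+r_0+s^2/2$. This proves the first assertion, and \eqref{h1} and \eqref{h2} follow by integration.

For $s\ge30\dg$ we have $\frac12((1+r)^2-1)\ge\frac16>m$. So \eqref{h3} will follow from
\begin{equation}\label{claim}
1+r\ge k:=\frac{\cos(\alpha/2)}{\cos(s+\alpha/2)}\qquad\text{where }\rho_1=1\text{ and }s\le30\dg.
\end{equation}
We may assume that the horn starts at a cut, which is horizontal and has length $d$. Let $a,b$ be the centers of the first arcs met on the two bodies, going from the cut toward the side of the horn. Up to a reflection,
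\begin{equation}\label{bar}
b-a=e^{i\alpha_1}+d+e^{-i\alpha_2}.
\end{equation}
On the arc centered at $a$, the point of the horn is $a+(1+r)u$ with $u=e^{i(\alpha_1+s)}$. The second body lies in the unit disk centered at $b$, so this point is within distance $1+r$ of $b$. This means $|b-a|^2\le2(1+r)\,u\cdot(b-a)$. On the other hand,
\begin{align*}
2k\,u\cdot(b-a)&=4\cos^2(\alpha/2)+2dk\cos(s+\alpha_1)\\
&\le4\cos^2(\alpha/2)+2d(\cos\alpha_1+\cos\alpha_2)\le|b-a|^2 ,
\end{align*}
because $k(\cos(s+\alpha_1)+\cos(s+\alpha_2))=\cos\alpha_1+\cos\alpha_2$ and $s+\alpha_2\le90\dg$. This gives \eqref{claim} on the first arc. On a later arc, a whole corner has been passed, so $2\varphi\ge\alpha_1+60\dg+2s\ge\alpha+2s$. Then \eqref{claim} persists by \eqref{growth}.
\end{proof}

\section{Analysis of the gaps}

\subsection{Gaps and their excess}
\begin{definition}
A \emph{gap} is the region swept by the three horns ending at a peak, when all three start at cuts. It is bounded by three cuts and by three \emph{pieces} of boundaries of bodies. We denote by $S$ the total length of the pieces and by $A$ the sum of the three openings. The \emph{excess} of a gap $\Gamma$ is
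\[
E=|\Gamma|-\lambda S+M .
\]
\end{definition}

The normals turn by $\pi$ in total along the three pieces. Therefore
\[
S+A+60\dg j=180\dg,
\]
where the integer $j$ is the number of whole corners contained in the pieces, minus the number of pieces contained in a single corner. By \eqref{h3} and the concavity of $H_m$, for $A\le120\dg$ we have
\begin{equation}\label{rough}
E\ge M+2H_m(0)+H_m(A)+(m-\lambda)(180\dg-60\dg j-A).
\end{equation}
In the same way, the choice $m=\lambda$ gives
\begin{equation}\label{A80}
E\ge M+2H_\lambda(0)+H_\lambda(80\dg)>4.3\,\e\qquad\text{whenever }A\ge80\dg .
\end{equation}
The right-hand side of \eqref{rough} is concave in $A$. It decreases with $j$ if $m>\lambda$, and it increases with $j$ and $A$ if $m<\lambda$. Table \ref{tab} bounds it from below at the endpoints of some intervals.

\begin{table}[h]
\begin{tabular}{c|c|c|c|c}
$j$ & interval for $A$ & $m$ & left endpoint & right endpoint\\ \hline
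$\le0$ & $[0,80\dg]$ & $0.053$ & $10.5$ & $10.7$\\
$1$ & $[15\dg,45\dg]$ & $0.053$ & $2.10$ & $1.93$\\
$\ge1$ & $[45\dg,60\dg]$ & $0.032$ & $1.87$ & $4.37$\\
$\ge2$ & $[0,5\dg]$ & $0.015$ & $-0.78$ & $2.37$
\end{tabular}
\medskip
\caption{Lower bounds given by \eqref{rough}, in units of $\e$.}\label{tab}
\end{table}

\begin{definition}
A gap is \emph{critical} if $A=0$ and $E<2.4\,\e$.
\end{definition}

The pieces of a critical gap have positive length, so $j\le2$, and $j\ge1$ by Table \ref{tab}. We say that the gap is of \emph{type I} if $j=1$ and of \emph{type II} if $j=2$. No piece contains two corners, since it would then carry the whole length $S=60\dg$. So each piece is either \emph{plain}, that is, contained in an arc, or \emph{bent}, that is, made of a corner and two adjacent subarcs. These subarcs are its \emph{wings}.

\subsection{The polygon of centers}
Go counterclockwise around a gap with $A=0$, and list the centers of the arcs that are met. They form a closed polygon, of signed area $\Pi$. A cut of length $d$ lies on a side of length $2+d$, and a corner gives a side of length $1$. Replacing each arc by its two extreme radii, we obtain
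\begin{equation}\label{poly}
|\Gamma|=\Pi+\frac{\sqrt3}4\,j-\frac S2 .
\end{equation}
Hence $E=\Pi-\sqrt7/4$ for type I, and $E=\Pi-F(w_0)=|\Gamma|-\gamma_2$ for type II.

We record two facts on a quadrilateral $a,b,q,p$ with
\[
|ab|=D,\qquad |bq|=V,\qquad |qp|=1,\qquad |pa|=U,\qquad UV\ge D.
\]
First, $16[a,b,q,p]^2=4|aq|^2|bp|^2-(U^2+V^2-D^2-1)^2$ by Bretschneider's formula, and $|aq||bp|\ge UV-D$ by Ptolemy's inequality. Thus, whenever the square root is defined,
\begin{equation}\label{ptol}
\big|[a,b,q,p]\big|\ge G(U,V,D):=\tfrac14\sqrt{\big((D-1)^2-(U-V)^2\big)\big((U+V)^2-(D+1)^2\big)} .
\end{equation}

Second, let $q,p$ be the successive centers of the wings of a bent piece, of lengths $z,y$. Set $\psi=60\dg-(y+z)/2$ and $\xi=(y-z)/2$. The normals at the two ends of the piece meet at a point $I$, and the triangle $pqI$ has the angles $\psi-\xi$ at $p$ and $\psi+\xi$ at $q$. In particular $|pI|+|qI|=\cos\xi/\cos\psi\le2$. If $a,b$ lie on the rays $pI,qI$ and $U,V\ge2$, it follows that
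\begin{equation}\label{cross}
[a,b,q,p]=\tfrac12\sin2\psi\,\big(|aI||bI|-|pI||qI|\big)\ge0 .
\end{equation}

\subsection{Gaps with one corner}
\begin{lemma}\label{small}
Consider a gap with $j=1$, $A\le15\dg$ and $E<2.8\,\e$. Let $\eta$ be the total length of its cuts. Then $E\ge\lambda A-A^2/8$. If $A=0$, then $E\ge0.28\,\eta$.
\end{lemma}
\begin{proof}
Each cut has length $d<0.05$. Otherwise \eqref{h2} and \eqref{h3} would give
\[
E\ge M+2H_\lambda(0)-\tfrac{4\sqrt2}3(\lambda-0.025)^{3/2}>2.8\,\e .
\]
The gap has four arcs, with centers $a,b,q,p$, where $|qp|=1$. By \eqref{bar}, the side associated with a cut of length $d$ and opening $\alpha$ has length between $(2+d)\cos(\alpha/2)$ and $2+d$. So $U,V,D\in[1.98,2.05]$.

Formula \eqref{poly} remains valid if, for each cut, we subtract the area enclosed between this side and the broken line \eqref{bar}. That area is $\frac12(\sin\alpha+d\sin\alpha_1+d\sin\alpha_2)$, which lies in $[0,(1+d)\alpha/2]$. Consequently $\Pi\ge S/2-\sqrt3/4>0$, and by \eqref{ptol}
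\[
E\ge G(U,V,D)-\frac{\sqrt7}4+\lambda A-\frac12\sum d\alpha .
\]
On $[1.98,2.05]^3$ we bound separately the two terms in each partial derivative of $\log G$. This gives $\partial_U\log G,\ \partial_V\log G\in[0.443,0.695]$ and $\partial_D\log G\in[0.474,0.650]$. Hence $G\in[0.638,0.7193]$, and all partial derivatives of $G$ lie in $[0.28,0.5]$. Since $G(2,2,2)=\sqrt7/4$, we get
\[
E\ge\lambda A-\frac18\sum\alpha^2+\sum\Big(0.28\cos\frac\alpha2-\frac\alpha2\Big)d,
\]
and both statements follow.
\end{proof}

The next two propositions involve the constant
\[
\kappa=\frac{\pi}{180\,\e}\,f'(x_0)=0.4317\ldots,\qquad\text{where}\quad f(x)=F\Big(4\sin\frac x2\Big)-F(w_0).
\]

\begin{proposition}\label{typeI}
In a gap of type I, the plain pieces are longer than $39.1\dg$. The wings $y,z$ lie in $(13.7\dg,23.2\dg)$ and satisfy $(y+z)/2>18.33\dg$. If $\zeta=y-y_0$ and $\zeta'=z-y_0$ are measured in degrees, then
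\begin{align}
E/\e&\ge0.114\,(\zeta-\zeta')^2/4,\label{I1}\\
E/\e&\ge\kappa(\zeta+\zeta')_++0.114\max(\zeta,\zeta',0)^2 .\label{I2}
\end{align}
\end{proposition}
\begin{proof}
Write $U+V=4+\sigma$ and $D=2+d$. Then $|U-V|\le\sigma$, and $\eta=\sigma+d<0.009$ by Lemma \ref{small}. The lengths of the plain pieces are the angles of the triangle $abI$ at $a$ and $b$, so they have the form $\psi+t$ and $\psi-t$. Put $\mu=\sin\xi$ and $\nu=D\sin t$. The law of sines and \eqref{cross} give
\begin{gather}
(U+V)\cos\psi=\cos\xi+D\cos t,\qquad (U-V)\sin\psi=\mu-\nu,\label{sines}\\
\Pi=\frac{D^2-1}4\tan\psi+\frac{(U-V)(\mu+\nu)}{4\cos\psi}.\label{PiI}
\end{gather}
From \eqref{sines} we deduce $|\mu-\nu|\le\sigma$ and
\[
\frac34-\cos\psi\ge\frac{3\sigma/4-d+\chi}{4+\sigma},\qquad \chi:=\frac{\mu^2}2+\frac{\nu^2}{2D}\ge0.7488\,\mu^2-\frac{\sigma|\mu|}2 .
\]
In particular $\frac12\le\cos\psi\le\frac34+\frac d4$, whence $\tan\psi>0.875$ and $\psi\ge\psi_0-0.38\,d$. In this range $\tan\psi$ is a convex function of $\cos\psi$, so
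\[
\tan\psi\ge\frac{\sqrt7}3+\frac{64}{9\sqrt7}\Big(\frac34-\cos\psi\Big).
\]
We insert these bounds in \eqref{PiI}, using $(D^2-1)/4\ge\frac34+d$:
\begin{align*}
E&\ge0.377\,\sigma+0.371\,d+0.5028\,\chi-\sigma(|\mu|+\sigma/2)\\
&\ge0.37\,\eta+0.3764\,\mu^2-1.26\,\sigma|\mu| .
\end{align*}
If $|\mu|\ge0.1$, the last expression exceeds $2.6\,\e$. So $|\mu|<0.1$, and
\begin{equation}\label{keyI}
E\ge0.24\,\eta+0.375\,\xi^2 .
\end{equation}
This gives \eqref{I1}. As $E<2.4\,\e$, it also gives $|\xi|+\eta<0.08$.

Now $|\sin t|\le(|\xi|+\sigma)/2$, so $\psi-|t|\ge\psi_0-0.5002\,(|\xi|+\eta)>39.1\dg$. By \eqref{sines}, $\cos\psi>0.747$, hence $(y+z)/2>18.33\dg$. The wings $60\dg-\psi\pm\xi$ thus lie between $18.33\dg-4.59\dg$ and $y_0+4.59\dg$.

Finally, let $u=(\zeta+\zeta')_+$. Then $u\le0.76\,\eta\cdot180/\pi<0.4$, so $0.24\,\eta/\e\ge5u$. Moreover $\max(\zeta,\zeta',0)^2\le(\zeta-\zeta')^2/4+4.7u$. Hence \eqref{keyI} implies \eqref{I2}.
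\end{proof}

\subsection{Gaps with two corners}
A gap of type II has one plain piece, whose length we call $x$. We call \emph{outer} the two wings that are joined to it by a cut. If $\ell_1,\ell_2,\ell_3$ are the lengths of the three pieces, \eqref{h1} and the convexity of $g$ give
\begin{equation}\label{three}
E\ge2g(\ell_1/2)+2g(\ell_2/2)+2g(\ell_3/2)-\gamma_2,\qquad \ell_1+\ell_2+\ell_3=60\dg .
\end{equation}

\begin{proposition}\label{typeII}
In a gap of type II, all pieces are shorter than $32\dg$, the outer wings lie in $(2.75\dg,17\dg)$, and $x>15\dg$. If $x\le18.15\dg$, then $E\ge0$. If $\Delta=x_0-x$ is measured in degrees, then
\begin{equation}\label{II}
E/\e\ge-0.472,\qquad E/\e\ge-\kappa\Delta,\qquad E/\e+0.057\,\Delta_+^2\ge-0.318 .
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1. Rough bounds.} By \eqref{three}, a piece of length $\ell$ gives $E\ge2g(\ell/2)+4g(15\dg-\ell/4)-\gamma_2$. This convex function of $\ell$ is minimal at $20\dg$ and exceeds $2.5\,\e$ at $6.6\dg$ and at $32\dg$. So all pieces have length in $(6.6\dg,32\dg)$. Each cut is shorter than $0.026$, since otherwise \eqref{h2} and \eqref{h3} with $m=0.015$ would give
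\[
E\ge M+2H_m(0)-\tfrac{4\sqrt2}3(0.002)^{3/2}+(m-\lambda)\tfrac\pi3>2.4\,\e .
\]
Let $c,p_1,q_1,q_2,p_2$ be the polygon of centers, $c$ being the center of the plain piece. Then $U=|cp_1|$, $V=|cp_2|$ and $W=|q_1q_2|$ lie in $[2,2.026]$. For any $U,V$ in this interval we have $U+V\ge4+|U-V|$, and hence
\begin{equation}\label{elem}
\big(k^2-(U-V)^2\big)\big((U+V)^2-l^2\big)\ge k^2(16-l^2)
\end{equation}
provided that $0\le l\le3$ and $0.026\,(4.026^2-l^2)\le8k^2$.

\smallskip
\emph{Step 2. The diagonal $p_1p_2$.} Its length $w$ satisfies
\begin{equation}\label{wx}
w^2=(U-V)^2+4UV\sin^2(x/2),
\end{equation}
so $0.23<w<1.12$. We write $\Pi=[c,p_1,p_2]+[p_1,q_1,q_2,p_2]$. The triangle is positively oriented. By Heron's formula and \eqref{elem} with $k=l=w$, its area is at least $\frac w4\sqrt{16-w^2}$. By Brahmagupta's inequality, the signed area of the quadrilateral is at least $-B$, where
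\[
B=\frac{w+W}4\sqrt{4-(W-w)^2},\qquad \frac{\partial B}{\partial W}=\frac{2-W(W-w)}{2\sqrt{4-(W-w)^2}} .
\]
This derivative is nonpositive for $w\le1$, and at most $0.07$ for $1\le w\le1.12$. Therefore
\begin{equation}\label{EF}
E\ge F(w)-F(w_0)
\end{equation}
for $w\le1$, and the same holds up to an error of $1.9\,\e$ for $w>1$.

On $(0,2)$, the derivative $F'$ has the sign of $7w-2w^2-4$. So $F$ decreases up to $w_*=(7-\sqrt{17})/4$ and then increases. We have the following approximate values:
\[
\begin{array}{c|ccccc}
w&0.55&0.64&w_*&0.92&1\\ \hline
(F(w)-F(w_0))/\e&2.90&0.19&-0.471&2.78&5.49
\end{array}
\]
Thus $0.55<w<0.92$, inequality \eqref{EF} holds, and $E\ge-0.472\,\e$. By \eqref{wx}, $w>0.55$ implies $x>15\dg$. Likewise $x\le18.15\dg$ implies $w<0.64$, hence $E\ge0$.

Next, write $w=4\sin(\tilde x/2)$. Then $\tilde x\ge x$ by \eqref{wx}, and $E\ge f(\tilde x)$. We compute
\begin{align*}
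f'(\tilde x)&=\tfrac14\Big(8-w^2-(2+2w-w^2)\sqrt{1+4/w}\Big),\\
f''(\tilde x)&=\frac{\sqrt{16-w^2}}8\Big(\frac{4-4w+4w^2+2w^3}{w^{3/2}\sqrt{4+w}}-2w\Big).
\end{align*}
On $(0,0.92]$ the function $(4-4w+4w^2+2w^3)w^{-3/2}$ decreases, because $3w^3+2w^2+2w<6$. The last bracket is positive at $w=0.92$. So $f''$ is positive and decreasing in this range, and $f''(x_0)>0.6$. With $\tilde\Delta=x_0-\tilde x\le\Delta$ in degrees, we obtain
\[
E/\e\ge-\kappa\tilde\Delta+0.09\,\tilde\Delta_+^2 .
\]
The last two inequalities in \eqref{II} follow, since $\kappa^2/(4\cdot0.147)<0.318$.

\smallskip
\emph{Step 3. The diagonal $cq_1$.} Let $y<32\dg$ be the outer wing centered at $p_1$. The angle $cp_1q_1$ equals $\omega=60\dg-y$. So $D=|cq_1|$ satisfies $D^2=U^2+1-2U\cos\omega$, and $1.21<D<1.76$. We write $\Pi=[c,p_1,q_1]+[c,q_1,q_2,p_2]$. By \eqref{cross}, \eqref{ptol} and \eqref{elem},
\[
\Pi\ge h(D)-\frac U2\sin\omega,\qquad h(D)=\frac{D-1}4\sqrt{16-(D+1)^2}.
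\]
In our range, $h'(D)=(8-D-D^2)/(2\sqrt{16-(D+1)^2})>\frac12$. Moreover $\partial D/\partial U$ is the cosine of the angle $p_1cq_1$, which is at most $30\dg$, while $\sin\omega\le\sqrt3/2$. So the lower bound increases with $U$, and we may take $U=2$. Its derivative with respect to $\omega$ is then $2h'(D)\sin\omega/D-\cos\omega$, which has the sign of
\[
(8-D-D^2)^2-(4-D)(5-D^2)^2=(D^2+D-4)(3-D)(3+D-D^2).
\]
As a function of $y$, the bound therefore decreases up to $y\simeq9.8\dg$ and then increases. It gives $E>2.43\,\e$ at $y=2.75\dg$ and $E>3.1\,\e$ at $y=17\dg$. Hence $2.75\dg<y<17\dg$. The other outer wing is symmetric.
\end{proof}

\section{Proof of the main theorem}
We distribute the left-hand side of \eqref{goal} among the Voronoi vertices and the bodies. Each vertex first receives $M$, together with $J(\mathcal H)$ for every horn that starts at a cut and ends at this vertex. Each junction also receives $J(\mathcal H)$ for the horn that starts there. In particular, the peak of a gap holds its excess.

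We call \emph{leading piece} of a critical gap its bent piece for type I, and its plain piece for type II. A payment made or received by a horn is charged to the vertex where the horn ends. We apply four rules.
\begin{enumerate}
\item[(R1)] A horn starting at a junction pays $4.4\,\e$ to this junction.
\item[(R2)] A horn starting at a cut pays $\tau(\alpha)\,\e$ to the opposite horn, where $\alpha$ is its opening in degrees and $\tau(\alpha)=\min\{\frac12(\alpha-55)_+,\,2.5\}$.
\item[(R3)] If a horn does not belong to a critical gap but the opposite horn does, it pays $0.8\,\e$. If the leading piece of that gap ends at their common cut, the amount goes to the body carrying this piece. Otherwise each of the two bodies joined by the cut receives $0.4\,\e$.
\item[(R4)] The excess of a critical gap is transferred to the body carrying its leading piece.
\end{enumerate}
The theorem rests on the following two facts about the resulting balances.

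\begin{proposition}\label{vert}
Every Voronoi vertex has a nonnegative balance.
\end{proposition}

\begin{proposition}\label{body}
Every body has a nonnegative balance.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
The rules are periodic and preserve the total. So Propositions \ref{vert} and \ref{body} give \eqref{goal}, that is, the upper bound. The lower bound is Proposition \ref{lower}.
\end{proof}

In the next two subsections, all areas and payments are expressed in units of $\e$.

\subsection{The balance of a vertex}
\begin{proof}[Proof of Proposition \ref{vert}]
Note that a horn which pays under (R3) has opening $0$.

\smallskip
\emph{Step 1. Vertices that are not the peak of a gap.} Consider a horn ending at such a vertex. If it starts at a junction, it contributes $-4.4$. If it starts at a cut, it contributes at least $H_\lambda(0)-0.8>-15.25$ when $\alpha\le55\dg$, and at least $H_\lambda(55\dg)-2.5>-5.3$ otherwise.

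At a peak, at least one horn comes from a junction, so the balance is at least $34.95-2\cdot15.25-4.4>0$.

At a junction with $r\ge0.012$, the outgoing horn has $J>-8.49$ by \eqref{h2}. The balance is at least $34.95-2\cdot15.25-8.49+4.4>0$.

At a junction with $r<0.012$, each incoming horn has $s_i\le s_*:=\arccos(1/1.012)$. Since $g(s)-\lambda s$ decreases on $[0,s_*]$, \eqref{h1} gives $J>-10.87$. So each incoming horn contributes at least $-11.67$, and the balance is at least $34.95-2\cdot11.67-14.45+4.4>0$.

\smallskip
\emph{Step 2. Gaps with $A=0$.} A critical gap has balance $0$. Any other has $E\ge2.4$ and pays at most $3\cdot0.8$.

\smallskip
\emph{Step 3. Gaps with $A>0$.} If two openings exceed $55\dg$, then $E\ge M+H_\lambda(0)+2H_\lambda(55\dg)>15$, while the payments are at most $7.5$. Otherwise the payments are at most $1.6+\tau(A)$. Moreover, a horn of opening $\alpha\in(0,5\dg)$ is opposite to a horn of opening at least $60\dg-\alpha$. With $A$ in degrees, it is thus enough to prove
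\begin{equation}\label{need}
E\ge1.6+\tau(A)-\tfrac12(5-A)_+ .
\end{equation}
The right-hand side is piecewise affine. It equals $-0.9$ at $0$, $1.6$ on $[5\dg,55\dg]$, and $4.1$ from $60\dg$ on.

For $A\ge80\dg$ we use \eqref{A80}. Let $A<80\dg$. If $j\le0$, \eqref{need} follows by concavity from the first row of Table \ref{tab}. If $j\ge1$ and $A\ge45\dg$, it follows from the third row by concavity and monotonicity. If $j\ge2$ and $A\le45\dg$, it follows in the same way from the fourth row. If $j=1$ and $15\dg\le A\le45\dg$, we use the second row. If $j=1$ and $A\le15\dg$, either $E\ge2.8$, or Lemma \ref{small} bounds $E$ from below by a concave function of $A$. The values of this function at $0$, $5\dg$ and $15\dg$ are at least $0$, $2.4$ and $1.7$, which is enough.
\end{proof}

\subsection{The balance of a body}
\begin{proof}[Proof of Proposition \ref{body}]
Fix a body $X$. We say that a piece has type I or II if it belongs to a gap of this type. We use constantly the bounds on lengths in Propositions \ref{typeI} and \ref{typeII}, and the fact that an arc has length $60\dg$.

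\smallskip
\emph{Step 1. Chains of leading pieces.} Consider an end of a leading piece on $X$. Let $Y$ be the other body at this cut, and suppose that the gap across the cut is critical.

If the leading piece has type I, the next piece on $X$ is plain, since two wings would cover less than $23.2\dg+32\dg$ of the arc.

If the leading piece has type II, its gap has an outer wing on $Y$. The next piece on $Y$ is then plain, since $17\dg+32\dg<60\dg$. So if the next gap has type II, its piece on $X$ is bent and begins with an outer wing.

In particular, consecutive leading pieces on $X$ have alternating types. We call \emph{chain} a maximal sequence of consecutive leading pieces. A chain either goes all around $X$, or has two ends, each of one of the following kinds.
\begin{enumerate}
\item[(a)] There is no critical gap across the cut. Then $X$ receives $0.8$ by (R3).
\item[(b)] The last piece has type II and is followed by an outer wing of type II.
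\item[(c)] The last piece has type I and is followed by a plain piece of type I.
\item[(d)] The last piece has type II and is followed by a plain piece of type I.
\end{enumerate}
We will show that the total excess of each chain is compensated by payments under (R3), no payment being used twice.

To each end of a leading piece we attach an \emph{offset} $\zeta$, in degrees. For type I, it is the length of the wing minus $y_0$. For type II, it is the length from this end to the corner lying beyond it, minus $y_0$. The two definitions agree at a common end. A piece of type II with offsets $\zeta,\zeta'$ has $\Delta=\zeta+\zeta'$. So \eqref{I2} and \eqref{II} give
\begin{equation}\label{lin}
E\ge\kappa(\zeta+\zeta')\quad\text{for type I},\qquad E\ge-\kappa(\zeta+\zeta')\quad\text{for type II}.
\end{equation}
Since $0.114(\zeta_+^2+\zeta'^{\,2}_+)\ge0.057(\zeta+\zeta')_+^2$, they also show that
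\begin{equation}\label{triple}
\text{three consecutive pieces of types I, II, I have total excess}\ \ge-0.318 .
\end{equation}
Recall that $E\ge0$ for type I and $E\ge-0.472$ for type II.

If the chain goes all around $X$, the bounds \eqref{lin} add up to $0$, and we are done.

\smallskip
\emph{Step 2. One end is of kind} (d). The other end of the last piece is less than $60\dg-39.1\dg-15\dg=5.9\dg$ away from its corner. So the chain consists of this piece alone, and its other end is of kind (a) or (b). In the first case we use $0.8>0.472$. In the second case $x<60\dg-39.1\dg-2.75\dg=18.15\dg$, so $E\ge0$. From now on, no end is of kind (d).

\smallskip
\emph{Step 3. One end is of kind} (b). The offset at this end is less than $17-18.59<-1.5$. If the other end is also of kind (b), the sum of the bounds \eqref{lin} is positive. If the chain finishes with a piece of type I, let $\zeta$ be the offset at the beginning of that piece. We apply \eqref{I2} to it and \eqref{lin} to the others. The total excess is at least
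\[
1.5\,\kappa-\kappa\zeta+0.114\,\zeta_+^2\ge1.5\,\kappa-\kappa^2/0.456>0 .
\]
Otherwise the chain finishes with a piece of type II and an end of kind (a). The payment $0.8$ compensates this piece, and the rest of the chain is empty or has just been treated.

\smallskip
\emph{Step 4. Both ends are of kind} (a). Two pieces of the chain with negative excess cannot lie on the same arc: together with the adjacent wings, they would cover more than $2(18.15\dg+13.7\dg)>60\dg$. So the total excess is at least $-3\cdot0.472>-1.6$, and the two payments suffice.

\smallskip
\emph{Step 5. The ends are of kinds} (c) \emph{and} (a). The arc containing the end of kind (c) has no room for a leading piece of type II, as $13.7\dg+39.1\dg+15\dg>60\dg$. So the chain has at most two such pieces. If it has two, it begins with the types I, II, I. By \eqref{triple}, the total excess is in all cases at least $-0.318-0.472>-0.8$.

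\smallskip
\emph{Step 6. Both ends are of kind} (c). They lie on different arcs, since $2\cdot13.7\dg+39.1\dg>60\dg$. So the chain is a single piece of type I, and there is nothing to prove, or it has the types I, II, I. It then contains two corners, so $X$ carries at most one such chain.

Let $\Gamma$ be the gap of type I across one end of the chain. On the other body at this cut, the gap of the chain has a plain piece. As two plain pieces of type I do not fit in one arc, $\Gamma$ has its bent piece there. Hence the far end of the piece of $\Gamma$ on $X$ lies on the cut joining the two plain pieces of $\Gamma$. If there is no critical gap across this far cut, $X$ receives $0.4$ by (R3), and \eqref{triple} concludes.

It remains to treat the case where both far cuts lead to critical gaps. Their pieces on $X$ begin less than $60\dg-13.7\dg-39.1\dg=7.2\dg$ away from the third corner. So they are one and the same bent piece of type II, of length $\ell$ say. One of its two cuts is shared with the plain piece of its gap. Across this cut, that plain piece is followed by a plain piece of type I, so $x<20.9\dg$. If $\ell\le8.5\dg$, then \eqref{three} and convexity would give
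\[
E\ge2g(4.25\dg)+2g(10.45\dg)+2g(15.3\dg)-\gamma_2>2.5,
\]
which is impossible. So the two extreme wings of the chain have total length less than $120\dg-2\cdot39.1\dg-8.5\dg=33.3\dg$. In each piece of type I, the mean of the wings exceeds $18.33\dg$. Therefore the two values of $|\zeta-\zeta'|/2$ add up to more than $3$. By \eqref{I1}, the two pieces of type I have total excess at least $0.057\cdot9>0.472$. This completes the proof.
\end{proof}

\subsection{A body of constant width that packs better}
\begin{proof}[Proof of Theorem \ref{second}]
Let
\[
P_\pm=\frac1{20}\big(\pm9,-\sqrt{19}\big),\qquad Q=\frac1{20}\big(0,\sqrt{319}-\sqrt{19}\big).
\]
Then $|P_\pm|=1/2$ and $|Q-P_\pm|=1$. Join the points $P_-,P_+,-P_-,Q,-P_+,P_-$, in this order, by five circular arcs centered at $Q,0,P_-,P_+,0$ respectively. They bound a convex body $K$. Each arc of radius $1$ is opposite to its center, and the two arcs of radius $1/2$ are opposite to each other. So $K$ has constant width $1$. A decomposition into sectors and triangles gives
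\[
|K|=\frac{\pi-\arccos(9/10)}2-\frac{9(\sqrt{319}-\sqrt{19})}{200}>0.73770 .
\]
Consider the hexagon bounded by the two vertical tangents to $K$ and by the tangents at the four boundary points of abscissa $\pm1/4$. It consists of two trapezoids of width $1/2$. Its area is thus the length of the chord of $K$ at abscissa $1/4$, namely
\[
\frac{\sqrt{51}}{10}+\frac{\sqrt{15}}4-\frac{\sqrt{319}}{20}<0.78937 .
\]
Its two vertical sides are opposite, parallel and of equal length. Such a hexagon tiles the plane by translations and half-turns, see e.g. \cite{KK}. Hence $\delta(K)>0.73770/0.78937>0.9345$.
\end{proof}

\section{Conclusion and perspectives}
In the packing of Section \ref{sspack}, the triangles do not all play the same role. Those of color $2$ carry a closed chain of six leading pieces, while the others carry none. Since we perturbed the packing into general position, our proof does not describe the case of equality. The slack in the other cases suggests the following statement.

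\smallskip
\noindent{\bf Conjecture.} Up to isometry, the packing of Section \ref{sspack} is the only periodic packing of $\T$ with density $\delta(\T)$.
\smallskip

We also leave open the largest value of $\delta$ among bodies of constant width. By Theorems \ref{main} and \ref{second}, it exceeds $0.9345$ and is not attained by the Reuleaux triangle. We do not claim that the body $K$ above is optimal.

\section{Appendix}
We list the values of $H_m(\alpha)/\e$ used in the paper. They are computed from \eqref{formH}, with an error of at most $0.002$.
\[
\begin{array}{c|ccccccc}
m\ \backslash\ \alpha&0&5\dg&15\dg&45\dg&55\dg&60\dg&80\dg\\ \hline
0.015&-3.444&-2.414&&&&&\\
0.032&-10.659&&&-2.270&&-1.670&\\
\lambda&-14.442&&&&-2.731&&-1.738\\
0.053&-22.541&&-12.964&-5.932&&&-3.111
\end{array}
\]

\end{document}
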